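\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\g}{\mathsf g}
\newcommand{\F}{\mathsf F}
\newcommand{\Kin}{\mathcal K}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title{Mean Field Limit for Cold Self-Gravitating Particles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the attractive pressureless Euler--Poisson system from Newton's law of gravitation for point masses, without softening or noise, in every dimension $d\ge2$. For monokinetic data that are separated and evenly spread at the interparticle scale, convergence holds on a time interval independent of $N$, and an example shows that this restriction on time is necessary. For deformed lattices it holds as long as the limiting solution is smooth. In dimension two we treat arbitrary well-prepared configurations, provided the force is softened at, or the particles stay farther apart than, a distance which may be smaller than any power of $1/N$. The non-monokinetic problem in dimension three is not solved here.
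\end{abstract}

\section{Introduction}

Much of cosmology and plasma physics rests on replacing $N$ particles interacting through the Coulomb force by a continuum. For general initial velocities the expected limit is the Vlasov--Poisson equation, whose derivation in dimension three is the central open problem of the subject. For monokinetic, or cold, data the expected limit is the pressureless Euler--Poisson system. Duerinckx and Serfaty \cite[Appendix]{S} justified it when the force is repulsive.

This paper falls short of the Vlasov--Poisson problem. It addresses the other restriction in \cite{S}, the sign of the force. Cold data with an attractive force form the standard model of dark matter, and they escape the modulated energy method because the potential energy then has the wrong sign.

Section \ref{s11} sets up the problem and reviews earlier work. The results are stated in Section \ref{s12} and discussed in Section \ref{s13}. Section \ref{s14} presents the ideas of the proofs.

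\subsection{Problem and background}\label{s11}
Let $d\ge2$, and let $\X$ be $\R^d$ or the torus $\T^d=\R^d/\mathbb Z^d$. We write $|x|$ for the distance from $x$ to the origin. Put
\[
\g_0(x)=|x|^{2-d}\quad(d\ge3),\qquad \g_0(x)=-\log|x|\quad(d=2),
\]
so that $-\Delta\g_0=c_d\delta_0$. On $\R^d$ we take $\g=\g_0$. On $\T^d$, $\g$ is the solution with zero mean of $-\Delta\g=c_d(\delta_0-1)$, and $\g-\g_0$ is smooth near the origin. In both cases $K=\nabla\g$ is odd and
\begin{equation}\label{K}
|\nabla^kK(x)|\le C|x|^{1-d-k},\qquad k=0,1,2.
\end{equation}
We study the gravitational $N$-body problem
\begin{equation}\label{newton}
\dot x_i=v_i,\qquad \dot v_i=\F_i(x):=\frac1N\sum_{j\ne i}K(x_i-x_j),\qquad i=1,\dots,N.
\end{equation}
If $v_i^0\approx u^0(x_i^0)$ and the empirical measure $\mu_N^t=\frac1N\sum_i\delta_{x_i^t}$ is initially close to $\mu^0$, one expects the limit
\begin{equation}\label{EP}
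\partial_t\mu+\operatorname{div}(\mu u)=0,\qquad \partial_tu+u\cdot\nabla u=K*\mu .
\end{equation}

The closest earlier results are the following.
\begin{itemize}
\item With $K$ replaced by $-K$, convergence to \eqref{EP} holds for all data with small modulated energy \cite{S}.
\item Without any sign condition, Hauray and Jabin \cite{HJ} treated forces bounded by $|x|^{-\alpha}$ with $\alpha<1$, and Bresch, Duerinckx and Jabin \cite{BDJ} treated square-integrable forces. Duerinckx and Jabin \cite{DJ} recently reached the planar Coulomb force. Nam and Nguyen \cite{NN} reached all sub-Coulomb forces in dimension three, in the presence of a vanishing noise. These works concern limits with a density in phase space, which excludes cold data.
\item For random data with a phase-space density, the Coulomb force has been treated with a cutoff at $N^{-1/3+\ep}$ \cite{LP} and $N^{-5/12+\ep}$ \cite{FP3} in dimension three, and at $N^{-2}$ in dimension two \cite{FP2}.
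\item For first order dynamics, attractive or sign-changing interactions are handled in \cite{H} below the Coulomb singularity, in \cite{BJW} with noise, and in \cite{NS} by a multiscale metric. Goodman, Hou and Lowengrub \cite{GHL} proved convergence of point vortices started on a grid.
\item Discreteness effects for \eqref{newton} near a lattice have been studied in the physics literature by linearization \cite{MB}.
\end{itemize}
We know of no earlier derivation of \eqref{EP} from \eqref{newton} in dimension $d\ge2$.

\subsection{Main results}\label{s12}
We consider solutions of \eqref{EP} on $[0,T]$ such that $\mu^t$ is a probability density, $u$ is continuous, and
\begin{equation}\label{A}
M:=\sup_{t\in[0,T]}\Big(\|\mu^t\|_{L^\infty}+\|\nabla u^t\|_{L^\infty}+\|\nabla^2\g*\mu^t\|_{L^\infty}\Big)<\infty .
\end{equation}
The equations are understood along the flow $Y^t$ of $u$. That is, $\mu^t=Y^t_\#\mu^0$, and $\ddot Y^t(x)=K*\mu^t(Y^t(x))$ for every $x$.

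Throughout, $h=N^{-1/d}$ with $N\ge2$, and $\sigma\in(0,1)$ is fixed but arbitrary. Given $\Lambda\ge1$, we call $y\in\X^N$ \emph{$\Lambda$-regular with respect to $\mu$} if
\begin{equation}\label{reg}
\min_{i\ne j}|y_i-y_j|\ge \frac h\Lambda
\qquad\text{and}\qquad
W_\infty\Big(\frac1N\sum_i\delta_{y_i},\mu\Big)\le\Lambda h .
\end{equation}
The second condition means that $\mu=\sum_j\mu_j$, where $\mu_j\ge0$ has mass $1/N$ and is supported in $\bar B(y_j,\Lambda h)$.

\begin{theo}\label{th1}
Assume \eqref{A} and let $\Lambda\ge1$. There are $T_0\in(0,T]$ and $C$, depending only on $d,\sigma,\Lambda,M,T$, with the following property. Suppose that $x^0$ is $\Lambda$-regular with respect to $\mu^0$ and that $\max_i|v_i^0-u^0(x_i^0)|\le\Lambda h$. Then the solution of \eqref{newton} exists on $[0,T_0]$, where it satisfies $\min_{i\neq j}|x_i^t-x_j^t|\ge h/C$ and
\[
\max_i\Big(|x_i^t-Y^t(x_i^0)|+|v_i^t-u^t(Y^t(x_i^0))|\Big)\le Ch^{1-\sigma}.
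\]
In particular $\frac1N\sum_i\delta_{(x_i^t,v_i^t)}$ converges weakly to $\mu^t(dx)\,\delta_{u^t(x)}(dv)$ for $t\le T_0$.
\end{theo}

For lattice data the restriction on time disappears.

\begin{theo}\label{th2}
Let $\X=\T^d$, and assume \eqref{A} and $u\in C([0,T],C^2)$. Let $\Psi$ be a $C^2$ diffeomorphism of $\T^d$ pushing Lebesgue measure to $\mu^0$. For $N=n^d$, let $\alpha_1,\dots,\alpha_N$ be the points of $(\frac1n\mathbb Z/\mathbb Z)^d$, and put $y_i^t=Y^t(\Psi(\alpha_i))$.

There are $\ep_0>0$, $n_0$ and $C$, independent of $N$, such that the following holds. If $n\ge n_0$ and
\[
\max_i\big(|x_i^0-y_i^0|+|v_i^0-u^0(y_i^0)|\big)\le\ep h\qquad\text{with }\ep\le\ep_0,
\]
then the solution of \eqref{newton} exists on all of $[0,T]$, and
\[
\max_i\big(|x_i^t-y_i^t|+|v_i^t-u^t(y_i^t)|\big)\le C(\ep+h\log n)\,h^{1-\sigma}.
\]
\end{theo}

In the plane we can dispense with \eqref{reg} and allow the particles to cluster. Let $p_s$ be the heat kernel of $\T^2$ and, for $a\ge0$, set
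\[
\g^a=2\pi\int_a^\infty(p_s-1)\,ds .
\]
Then $\g^0=\g$, and $\g^{r^2}$ is the potential softened at distance $r$. We also set
\[
\Kin(t)=\frac1N\sum_i|v_i^t-u^t(x_i^t)|^2,\qquad W(t)=W_2(\mu_N^t,\mu^t).
\]

\begin{theo}\label{th3}
Let $\X=\T^2$ and let $(\mu,u)$ be a $C^1$ solution of \eqref{EP} on $[0,T]$. Let $0<r\le N^{-1/2}$ and $\ell=1+\log(1/r)$. Consider, on $[0,T']\subset[0,T]$, either
\begin{itemize}
\item[(i)] any solution of \eqref{newton} with $\g$ replaced by $\g^{r^2}$, or
\item[(ii)] a solution of \eqref{newton} whose particles stay at mutual distances at least $r$.
\end{itemize}
Then, with $C$ depending only on the $C^1$ norm of $(\mu,u)$,
\[
\Kin(t)+\ell\,W(t)^2\le C\big(\Kin(0)+\ell\,W(0)^2\big)\,e^{Ct\sqrt\ell},\qquad t\le T'.
\]
In particular, if $\Kin(0)+W(0)^2\le N^{-c}$ for some $c>0$ and $\log(1/r)=o(\log^2N)$, then $\Kin(t)+W(t)^2\le N^{-c+o(1)}$.
\end{theo}

\subsection{Comments on the assumptions}\label{s13}
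Hypothesis \eqref{A} combines the conditions imposed in the two theorems of \cite{S} in the Coulomb case. It does not require $\mu$ to be continuous or bounded below. For instance, it covers the collapse of a uniform ball before the singular time.

Condition \eqref{reg} involves no symmetry and no balance of forces. Suppose $\mu^0$ is the image of the uniform measure on a cube by a bi-Lipschitz map. Divide the cube into $N$ equal subcubes, pick any point in the middle half of each, and take the images. The resulting configuration is regular. The map $\Psi$ of Theorem \ref{th2} exists whenever $\mu^0$ is smooth and positive \cite{Mo}.

The restriction to $[0,T_0]$ in Theorem \ref{th1} cannot be removed. Appendix \ref{app} gives regular data at rest, approximating the stationary solution $(\mu,u)=(1,0)$, for which all particles collide in pairs at a time independent of $N$. The modulated kinetic energy blows up at that time. This is a real difference with the repulsive case.

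Theorem \ref{th3} applies to independent initial positions, since $W(0)$ is then bounded by a negative power of $N$ with high probability. In case (i) it is unconditional and allows $r=\exp(-(\log N)^{2-\ep})$. In case (ii) it is only a continuation criterion: we do not prove that the unsoftened dynamics satisfies the separation assumption.

\subsection{The method}\label{s14}
For Theorems \ref{th1} and \ref{th2} we compare $x_i^t$ with a fluid trajectory $y_i^t$, and follow the consistency and stability scheme of vortex methods \cite{GHL}. The difficulty lies in the choice of a norm for $e_i=x_i-y_i$.

The supremum norm loses a factor $\log N$, because $\nabla K$ just fails to be integrable. No unbounded loss is affordable in Theorem \ref{th1}: the force exerted by a nearest neighbor is of order $h$, and a relative displacement of order $h$ can already produce a collision. However, collisions depend only on differences $e_i-e_j$. We therefore use the discrete H\"older norm
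\[
\|e\|_y=\max_i|e_i|+\max_{i\ne j}\frac{|e_i-e_j|}{|y_i-y_j|^\sigma},\qquad e\in(\R^d)^N .
\]
In this norm the force is Lipschitz, uniformly in $N$, up to the scale at which collisions become possible.

\begin{prop}\label{stab}
Let $\mu$ be a probability density with $\|\mu\|_{L^\infty}+\|\nabla^2\g*\mu\|_{L^\infty}\le M$, and let $y$ be $\Lambda$-regular with respect to $\mu$. If $\|e\|_y\le h^{1-\sigma}/(8\Lambda)$, then $|e_i-e_j|\le\frac18|y_i-y_j|$ for all $i,j$, and
\[
\|\F(y+e)-\F(y)\|_y\le C\|e\|_y,
\]
where $C$ depends only on $d,\sigma,\Lambda,M$.
\end{prop}

This is a discrete and nonlinear version of the classical H\"older estimate for singular integrals. In the same norm, the discrepancy between the discrete force and the mean field is $O(h^{1-\sigma})$, which is exactly the size of the admissible ball. This gives a time of order one. For lattices, the odd cancellation used in \cite{GHL} gains almost a full power of $h$, and the solution never leaves the ball.

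For Theorem \ref{th3} we keep the modulated energy identity of \cite{S}, but we no longer use the potential energy as a distance. We decompose $\g$ into scales and bound the contribution of each scale by $CW_2^2$, however concentrated $\mu_N$ may be. This is a substitute for Loeper's inequality \cite{L}, which needs both measures to be bounded. Summing over the scales costs a factor $\ell$. Since the equation is of second order, only $\sqrt\ell$ enters the exponential, as in \cite{LP}.

Section \ref{s2} deduces Theorems \ref{th1} and \ref{th2} from Proposition \ref{stab} and two consistency estimates. These are proved in Sections \ref{s3} and \ref{s4}. Section \ref{s5} contains the proof of Theorem \ref{th3}.

\section{Main proof}\label{s2}

For a configuration $y$ and a density $\mu$, define the force discrepancy
\[
\mathsf r_i(y,\mu)=\F_i(y)-K*\mu(y_i).
\]

\begin{prop}\label{cons}
For $y$ and $\mu$ as in Proposition \ref{stab}, we have $\|\mathsf r(y,\mu)\|_y\le Ch^{1-\sigma}$, where $C$ depends only on $d,\sigma,\Lambda,M$.
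\end{prop}

\begin{prop}\label{latt}
Let $X$ be a $C^2$ diffeomorphism of $\T^d$, let $\mu=X_\#dx$, and let $y_i=X(\alpha_i)$ with the $\alpha_i$ of Theorem \ref{th2}. Then $\max_i|\mathsf r_i(y,\mu)|\le Ch^2\log n$, where $C$ depends only on $d$, the $C^2$ norm of $X$ and the Lipschitz constant of $X^{-1}$.
\end{prop}

Let $y^0$ be $\Lambda$-regular with respect to $\mu^0$. Put $y_i^t=Y^t(y_i^0)$ and $L=e^{MT}$. The map $Y^t$ and its inverse are $L$-Lipschitz. Pushing forward the decomposition of $\mu^0$, we see that $y^t$ is $L\Lambda$-regular with respect to $\mu^t$. Writing $\|\cdot\|=\|\cdot\|_{y^0}$, we also have
\begin{equation}\label{norms}
L^{-1}\|e\|\le\|e\|_{y^t}\le L\|e\|,\qquad \|e\|\le Ch^{-\sigma}\max_i|e_i| .
\end{equation}

Write $x_i^t=y_i^t+e_i^t$ with $e_i^t\in\R^d$ continuous in time. On the torus we choose $e_i^0$ of minimal length. Then $\dot e_i^t=v_i^t-u^t(y_i^t)$, and
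\[
\ddot e^t=\F(y^t+e^t)-\F(y^t)+\mathsf r(y^t,\mu^t).
\]

Set $\eta=1/(8L^2\Lambda)$ and suppose that $\|e^0\|<\eta h^{1-\sigma}$. As long as
\begin{equation}\label{boot}
\|e^t\|\le\eta h^{1-\sigma},
\end{equation}
Proposition \ref{stab} applies to $y^t$. The particles then stay at distances at least $7h/(8L\Lambda)$, so the solution of \eqref{newton} can be continued. Moreover
\[
\|\ddot e^t\|\le C\|e^t\|+\|\mathsf r(y^t,\mu^t)\| .
\]
By Gronwall's lemma, as long as \eqref{boot} holds and $t\le T$,
\begin{equation}\label{gron}
\|e^t\|+\|\dot e^t\|\le C_1\delta,\qquad
\delta:=\|e^0\|+\|\dot e^0\|+\sup_{t\le T}\|\mathsf r(y^t,\mu^t)\| ,
\end{equation}
with $C_1$ independent of $N$.

\begin{proof}[Proof of Theorem \ref{th1}]
Take $y^0=x^0$, so that $e^0=0$. By \eqref{norms} and Proposition \ref{cons}, $\delta\le C_2h^{1-\sigma}$. Integrating the bound on $\dot e$ in \eqref{gron} gives $\|e^t\|\le C_1C_2\,t\,h^{1-\sigma}$. Let
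\[
T_0=\min\Big(T,\frac{\eta}{2C_1C_2}\Big).
\]
Equality cannot occur in \eqref{boot} for $t\le T_0$, so \eqref{gron} holds on $[0,T_0]$. This proves the stated estimates. The weak convergence follows because $W_\infty(\frac1N\sum_i\delta_{y_i^t},\mu^t)\le L\Lambda h$ and $u^t$ is Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Take $y_i^0=\Psi(\alpha_i)$. The images under $\Psi$ of the cubes of side $h$ centered at the $\alpha_i$ show that $y^0$ is $\Lambda$-regular, with $\Lambda$ depending only on $d$ and $\Psi$. The maps $X=Y^t\circ\Psi$ satisfy the assumptions of Proposition \ref{latt} uniformly in $t\le T$. Hence, by \eqref{norms},
\[
\delta\le C(\ep+h\log n)h^{1-\sigma}.
\]
For $\ep_0$ small and $n_0$ large, we have $\max(1,C_1)\,\delta\le\frac12\eta h^{1-\sigma}$. Then \eqref{boot} and \eqref{gron} hold up to time $T$.
\end{proof}

\section{Proof of Proposition \ref{stab}}\label{s3}

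We write $y_{ij}=y_i-y_j$ and $e_{ij}=e_i-e_j$. In this section, and in the proof of Proposition \ref{cons}, constants depend only on $d,\sigma,\Lambda,M$.

\subsection{Sums over a regular configuration}
By the separation in \eqref{reg}, a ball of radius $R\ge h/\Lambda$ contains at most $CNR^d$ of the points. Summing over dyadic shells gives, for such $R$ and for $a\in\{\sigma,1-\sigma,1\}$,
\begin{gather}
\frac1N\sum_{j:\,0<|y_{ij}|\le R}|y_{ij}|^{a-d}\le CR^a,\qquad
\frac1N\sum_{j:\,|y_{ij}|>R}|y_{ij}|^{-a-d}\le CR^{-a},\label{sum1}\\
\frac1N\sum_{j:\,0<|y_{ij}|\le R}|y_{ij}|^{-d}\le C\Big(1+\log_+\frac Rh\Big).\label{sum2}
\end{gather}
The logarithm in \eqref{sum2} disappears if the sign of the kernel is taken into account.

\begin{lem}\label{cancel}
For every $i$ and every $R\ge h/\Lambda$,
\[
\Big|\frac1N\sum_{j:\,|y_{ij}|>R}\nabla K(y_{ij})\Big|\le C .
\]
\end{lem}

\begin{proof}
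By \eqref{sum2}, the terms with $|y_{ij}|\le4\Lambda h$ contribute at most $C$. So do those with $|y_{ij}|>1/8$, since there are at most $N$ of them. We may therefore assume $4\Lambda h\le R\le1/8$.

For $|y_{ij}|>R$, \eqref{K} gives
\[
\Big|\frac1N\nabla K(y_{ij})-\int\nabla K(y_i-z)\,d\mu_j(z)\Big|\le\frac{Ch}{N|y_{ij}|^{d+1}} .
\]
By \eqref{sum1}, these errors add up to at most $Ch/R\le C$.

The measures $\sum_{|y_{ij}|>R}\mu_j$ and $\mathbf 1_{|z-y_i|>R}\,\mu$ are both bounded by $\mu$. They agree outside the annulus $\{\frac34R\le|z-y_i|\le\frac54R\}$, on which the integral of $|\nabla K(y_i-z)|$ against $\mu$ is at most $C$. It remains to bound the convolution $(\mathbf 1_{|\cdot|>R}\nabla K)*\mu$.

For this we use Cotlar's argument. Let $\chi_R$ be a standard mollifier supported in $B(0,R)$. For $|z|\le2R$,
\[
|\nabla^2\g*\chi_R(z)|=|K*\nabla\chi_R(z)|\le CR^{-d}.
\]
For $|z|>2R$,
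\[
|\nabla^2\g*\chi_R(z)-\nabla K(z)|\le CR|z|^{-d-1}.
\]
Thus $\nabla^2\g*\chi_R-\mathbf 1_{|\cdot|>R}\nabla K$ has $L^1$ norm at most $C$, and
\[
\big\|(\mathbf 1_{|\cdot|>R}\nabla K)*\mu\big\|_{L^\infty}\le\|\nabla^2\g*\mu\|_{L^\infty}+C\|\mu\|_{L^\infty}\le C.\qedhere
\]
\end{proof}

\subsection{Proof of the proposition}
Let $m=\|e\|_y$. Since $|y_{ij}|\ge h/\Lambda$ for $i\neq j$,
\begin{equation}\label{small}
|e_{ij}|\le m|y_{ij}|^\sigma\le\frac1{8\Lambda}\Big(\frac h{|y_{ij}|}\Big)^{1-\sigma}|y_{ij}|\le\frac18|y_{ij}| .
\end{equation}
This is the first assertion. Put $D_i=\F_i(y+e)-\F_i(y)=\frac1N\sum_{j\ne i}D_{ij}$, where
\[
D_{ij}=\int_0^1\nabla K(y_{ij}+\lambda e_{ij})\,e_{ij}\,d\lambda .
\]
By \eqref{K} and \eqref{small},
\begin{equation}\label{Dij}
|D_{ij}|\le Cm|y_{ij}|^{\sigma-d}.
\end{equation}

\smallskip\noindent{\bf Step 1}: {\it the supremum.} We use \eqref{sum1} with $R=1$ for the terms with $|y_{ij}|\le1$, and $|D_{ij}|\le Cm$ for the others. This gives $|D_i|\le Cm$.

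\smallskip\noindent{\bf Step 2}: {\it differences, near part.} Fix $i\ne k$ and let $\rho=|y_{ik}|$. If $|y_{ij}|\le4\rho$, then $|y_{kj}|\le5\rho$. By \eqref{Dij} and \eqref{sum1}, such indices $j$ contribute at most $Cm\rho^\sigma$ to each of $D_i$ and $D_k$.

\smallskip\noindent{\bf Step 3}: {\it differences, far part.} Let $|y_{ij}|>4\rho$, and set $p=y_{ij}+\lambda e_{ij}$ and $p'=y_{kj}+\lambda e_{kj}$. Since $e_{ij}=e_{ik}+e_{kj}$,
\begin{equation}\label{split}
D_{ij}-D_{kj}=\nabla K(y_{ij})e_{ik}
+\int_0^1\big(\nabla K(p)-\nabla K(y_{ij})\big)e_{ik}\,d\lambda
+\int_0^1\big(\nabla K(p)-\nabla K(p')\big)e_{kj}\,d\lambda .
\end{equation}
We sum each of the three terms over these $j$ and divide by $N$.

By Lemma \ref{cancel}, the first term contributes at most $C|e_{ik}|\le Cm\rho^\sigma$.

The second is bounded by $Cm|y_{ij}|^{\sigma-d-1}\cdot m\rho^\sigma$. By \eqref{sum1} it contributes at most $Cm\rho^{\sigma-1}\cdot m\rho^\sigma$. Moreover $m\rho^{\sigma-1}\le\frac18$ by \eqref{small}.

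For the third, \eqref{small} shows that $|p|\ge\frac78|y_{ij}|$, and that $p$ and $p'$ are joined by a segment of length at most $\frac98\rho$. This segment stays at distance at least $\frac12|y_{ij}|$ from the origin. The term is therefore bounded by $C\rho|y_{ij}|^{-d-1}\cdot m|y_{ij}|^\sigma$, and by \eqref{sum1} it contributes at most $Cm\rho^\sigma$.

Altogether $|D_i-D_k|\le Cm\rho^\sigma$, which completes the proof. \qed

\section{The force discrepancy}\label{s4}

\subsection{Proof of Proposition \ref{cons}}
Write $\mathsf r_i=\sum_j\mathsf r_{ij}$, where
\[
\mathsf r_{ij}=\frac{\mathbf 1_{j\ne i}}NK(y_{ij})-\int K(y_i-z)\,d\mu_j(z).
\]
By \eqref{sum1} and the boundedness of $\mu$,
\[
\sum_{|y_{ij}|\le4\Lambda h}|\mathsf r_{ij}|\le Ch+\|\mu\|_{L^\infty}\int_{|z|\le5\Lambda h}|K|\le Ch .
\]
If $|y_{ij}|>4\Lambda h$, then $|\mathsf r_{ij}|\le ChN^{-1}|y_{ij}|^{-d}$. With \eqref{sum2} we obtain
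\begin{equation}\label{near}
\sum_{|y_{ij}|\le R}|\mathsf r_{ij}|\le Ch\Big(1+\log_+\frac Rh\Big)\qquad\text{for }R\ge4\Lambda h .
\end{equation}
The terms with $|y_{ij}|>4\Lambda$ add up to at most $Ch$. Taking $R=4\Lambda$ gives $|\mathsf r_i|\le Ch(1+\log\frac1h)\le Ch^{1-\sigma}$.

Now fix $i\ne k$, and let $\rho=|y_{ik}|$ and $R=4(\rho+\Lambda h)\le C\rho$. For $|y_{ij}|>R$,
\[
\mathsf r_{ij}-\mathsf r_{kj}=\int\Big(K(y_i-y_j)-K(y_i-z)-K(y_k-y_j)+K(y_k-z)\Big)\,d\mu_j(z).
\]
The integrand is a second difference with increments of lengths $\rho$ and at most $\Lambda h$. The corresponding parallelogram is at distance at least $\frac34|y_{ij}|$ from the origin. Hence
\[
|\mathsf r_{ij}-\mathsf r_{kj}|\le C\rho hN^{-1}|y_{ij}|^{-d-1},
\]
and these terms add up to at most $Ch$ by \eqref{sum1}.

The remaining indices satisfy $|y_{ij}|\le R$ and $|y_{kj}|\le2R$, so \eqref{near} applies to both $i$ and $k$. Since $\rho\ge h/\Lambda$, we conclude that
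\[
|\mathsf r_i-\mathsf r_k|\le Ch\Big(1+\log_+\frac\rho h\Big)\le Ch^{1-\sigma}\rho^\sigma.\qed
\]

\subsection{Proof of Proposition \ref{latt}}
Fix a lattice point $\alpha=\alpha_i$ and let $G(\beta)=K(X(\alpha)-X(\alpha+\beta))$. Then
\[
\mathsf r_i=h^d\sum_{\beta\ne0}G(\beta)-\int_{\T^d}G,
\]
where the sum runs over the lattice.

Let $A=DX(\alpha)$ and $K_0=\nabla\g_0$. Near the origin, $X(\alpha)-X(\alpha+\beta)=-A\beta+Q(\beta)$, with $|\nabla^kQ|\le C|\beta|^{2-k}$ for $k=0,1,2$. Choose $\beta_0\in(0,1/4)$, depending only on the stated norms, such that for $|\beta|\le\beta_0$ we have $|Q(\beta)|\le\frac12|A\beta|$ and $|A\beta|\le\frac18$. Let $\chi$ be a smooth even cutoff, supported in $B(0,\beta_0)$ and equal to one on $B(0,\beta_0/2)$.

The function $G_0(\beta)=\chi(\beta)K_0(-A\beta)$ is odd and integrable. Its lattice sum and its integral both vanish. We may thus replace $G$ by $S=G-G_0$ in the formula for $\mathsf r_i$.

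On $B(0,\beta_0/2)$, $S$ is the sum of $K_0(-A\beta+Q)-K_0(-A\beta)$ and of a function bounded in $C^2$. Outside this ball, $S$ is bounded in $C^2$. The homogeneity of $K_0$ and the chain rule then give
\[
|S(\beta)|\le C|\beta|^{2-d},\qquad|\nabla^2S(\beta)|\le C|\beta|^{-d}.
\]
The integral of $|S|$ over the cube of side $h$ centered at the origin is at most $Ch^2$. On the cube centered at a lattice point $\beta\ne0$, the error of the midpoint rule is at most $Ch^{d+2}|\beta|^{-d}$. These errors add up to at most $Ch^2\log n$. \qed

\section{The two-dimensional case}\label{s5}

In this section $\X=\T^2$ and $\nu=\mu_N-\mu$. We write $W=W_2(\mu_N,\mu)$, and $\triangle$ denotes the diagonal. Constants depend only on the $C^1$ norm of $(\mu,u)$.

The balls of radius $(2\pi N\|\mu\|_{L^\infty})^{-1/2}$ centered at the particles carry at most half of the mass of $\mu$. Therefore
\begin{equation}\label{lower}
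r^2\le\frac1N\le CW^2 .
\end{equation}

\subsection{The estimate at one scale}

\begin{lem}\label{scale}
Let $0<R\le1$. Let $k$ be a kernel such that $\nabla_x^i\nabla_y^jk$ is continuous and
\[
|\nabla_x^i\nabla_y^jk(x,y)|\le R^{-i-j}e^{-|x-y|/R}\qquad\text{for } i,j\in\{0,1\}.
\]
Then $|\iint k\,d\nu\,d\nu|\le CW^2$, with $C$ independent of $R$.
\end{lem}

\begin{proof}
Partition $\T^2$ into equal squares $Q$ of side between $R/2$ and $R$, and let $Q^*$ be the closed $R$-neighborhood of $Q$. Let $\gamma(dx,dy)$ be an optimal coupling of $\mu$ and $\mu_N$. Put
\[
c_Q=\int_{x\in Q}|x-y|^2d\gamma,\qquad c_Q'=\int_{y\in Q}|x-y|^2d\gamma,\qquad b_Q=\sqrt{c_Q}+\sqrt{c'_Q}.
\]
Then $\sum_Qb_Q^2\le4W^2$. We claim that for every $\phi\in C^1$,
\begin{equation}\label{claim}
\Big|\int\phi\,d\nu\Big|\le C\sum_Qb_Q\sup_{Q^*}\big(|\phi|+R|\nabla\phi|\big).
\end{equation}

The left-hand side equals $|\int(\phi(y)-\phi(x))\,d\gamma|$. Since $\mu(Q)\le CR^2$, the Cauchy--Schwarz inequality gives
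\begin{equation}\label{cs}
\int_{x\in Q}|x-y|\,d\gamma\le CR\sqrt{c_Q}.
\end{equation}
With the mean value theorem, this handles the pairs for which $|x-y|\le R$.

The other pairs contribute at most $\sum_Q(m_Q+m_Q')\sup_Q|\phi|$, where
\[
m_Q=\gamma(x\in Q,\ |x-y|>R),\qquad m'_Q=\gamma(y\in Q,\ |x-y|>R).
\]
By \eqref{cs}, $m_Q\le C\sqrt{c_Q}$. If $c_Q'\le R^4$, then $m_Q'\le c_Q'/R^2\le\sqrt{c'_Q}$. Otherwise put $\rho=(c'_Q)^{1/4}\ge R$. Distinguishing whether or not $|x-y|\le\rho$, we get
\[
m_Q'\le\mu\big(\{x:\operatorname{dist}(x,Q)\le\rho\}\big)+\frac{c_Q'}{\rho^2}\le C\sqrt{c_Q'} .
\]
This proves \eqref{claim}.

We apply \eqref{claim} to $\phi(x)=\int k(x,y)\,d\nu(y)$, and then again to $k(x,\cdot)$ and $\nabla_xk(x,\cdot)$. This yields
\[
\Big|\iint k\,d\nu\,d\nu\Big|\le C\sum_{Q,Q'}b_Qb_{Q'}e^{-\operatorname{dist}(Q,Q')/R}\le C\sum_Qb_Q^2 .\qedhere
\]
\end{proof}

\subsection{The modulated potential energy and the commutator}
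Let $a=r^2$ in case (i) of Theorem \ref{th3}, and $a=0$ in case (ii). Define
\[
\mathcal F=\iint_{\triangle^c}\g^a(x-y)\,d\nu\,d\nu,\qquad
\mathcal C=\iint_{\triangle^c}(u(x)-u(y))\cdot\nabla\g^a(x-y)\,d\nu\,d\nu .
\]
Here the removal of the diagonal means that the terms $i=j$ are omitted from the double sum over particles.

\begin{lem}\label{FC}
We have $|\mathcal F|+|\mathcal C|\le C\ell W^2$.
\end{lem}

\begin{proof}
Let $b=\max(a,r^4)$, and first replace $\g^a$ by $\g^b$. Restoring the diagonal does not change $\mathcal C$. It changes $\mathcal F$ by $\g^b(0)/N$, which is $O(\ell W^2)$ by \eqref{lower}. Once the diagonal is restored, additive constants in the kernel play no role, because $\nu$ has mass zero.

For $s\le1$ and $0\le j\le3$, the heat kernel satisfies
\[
|\nabla^jp_s(x)|\le Cs^{-1-j/2}e^{-|x|^2/(8s)}.
\]
Since $u$ is $C^1$, the kernels $s\,p_s(x-y)$ and $s\,(u(x)-u(y))\cdot\nabla p_s(x-y)$ satisfy the assumption of Lemma \ref{scale} with $R=\sqrt s$, up to a constant factor. For $s\ge1$, $p_s-1$ and its derivatives are $O(e^{-s})$, and we use the lemma with $R=1$. Integrating in $s$, we bound both quantities by
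\[
CW^2\Big(\ell+\int_b^1\frac{ds}s\Big)\le C\ell W^2 .
\]
This settles case (i).

In case (ii) there remains the kernel $\g-\g^b=2\pi\int_0^b(p_s-1)\,ds$, with $b=r^4$. For $s\le1$, the function $p_s(x)+|x||\nabla p_s(x)|$ is at most $C|x|^{-2}$ and has $L^1$ norm at most $C$. The pairs of distinct particles therefore contribute at most $Cb/r^2=Cr^2$. The terms involving $\mu$, and the constant, contribute at most $Cb$. We conclude with \eqref{lower}.
\end{proof}

\subsection{Proof of Theorem \ref{th3}}
{\bf Step 1}: {\it the energy identity.} This is the computation of \cite[Appendix]{S} with the opposite sign. Put $w_i=v_i-u(x_i)$ and
\[
E_i=\frac1N\sum_{j\ne i}\nabla\g^a(x_i-x_j)-\nabla\g^a*\mu(x_i).
\]
By \eqref{EP},
\[
\dot w_i=E_i-(w_i\cdot\nabla)u(x_i)+(\nabla\g^a-\nabla\g)*\mu(x_i).
\]
The last term is at most $2\pi a\|\nabla\mu\|_{L^\infty}\le Cr^2$ in absolute value.

The continuity equation and the oddness of $\nabla\g^a$ give
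\[
\frac{d\mathcal F}{dt}=\frac2N\sum_iv_i\cdot E_i-2\int u\cdot(\nabla\g^a*\nu)\,d\mu=\frac2N\sum_iw_i\cdot E_i+\mathcal C .
\]
The terms containing $E_i$ cancel in the derivative of $\Kin-\mathcal F$. By Lemma \ref{FC} and \eqref{lower},
\[
\frac d{dt}(\Kin-\mathcal F)\le C\Kin+Cr^4+|\mathcal C|\le C(\Kin+\ell W^2).
\]
Integrating, and using Lemma \ref{FC} at times $0$ and $t$, we obtain
\begin{equation}\label{kin}
\Kin(t)\le\Kin(0)+C\ell\big(W(0)^2+W(t)^2\big)+C\int_0^t(\Kin+\ell W^2)\,ds .
\end{equation}

\smallskip\noindent{\bf Step 2}: {\it the transport distance.} Choose an optimal decomposition $\mu^0=\sum_i\mu_i$, in which $\mu_i$ is the mass sent to $x_i^0$. Set
\[
D(t)^2=\sum_i\int|x_i^t-Y^t(z)|^2\,d\mu_i(z).
\]
Then $W\le D$, with equality at $t=0$. For almost every $t$,
\[
\frac d{dt}|x_i^t-Y^t(z)|\le|w_i|+C|x_i^t-Y^t(z)|.
\]
It follows that
\begin{equation}\label{dist}
\frac d{dt}(\ell D^2)\le C\ell D^2+2\ell D\sqrt\Kin\le C\sqrt\ell\,(\Kin+\ell D^2).
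\end{equation}

\smallskip\noindent{\bf Step 3}: {\it conclusion.} Let $Z=\Kin+\ell D^2$. We integrate \eqref{dist} and insert the result in \eqref{kin} to bound $\ell W(t)^2$. This gives
\[
Z(t)\le CZ(0)+C\sqrt\ell\int_0^tZ(s)\,ds ,
\]
and Gronwall's lemma proves the estimate. The last assertion of the theorem follows because $\ell\,e^{CT\sqrt\ell}=N^{o(1)}$ when $\ell=o(\log^2N)$. \qed

\appendix
\section{Collisions at a time independent of $N$}\label{app}

\begin{prop}
Let $\X=\T^d$. There are $\Lambda$ and $t_*>0$ with the following property. For every $n\ge1$ there is a configuration of $N=2n^d$ particles at rest, $\Lambda$-regular with respect to $\mu=1$, whose evolution under \eqref{newton} satisfies $|v_i^t|\to\infty$ for all $i$ as $t\uparrow t_*$.
\end{prop}

\begin{proof}
Let $\Gamma=(\frac1n\mathbb Z/\mathbb Z)^d$. The functions $\sum_{\alpha\in\Gamma}\g(x+\alpha)$ and $n^{d-2}\g(nx)$ have the same Laplacian and zero mean, so they coincide. Hence
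\[
\sum_{\alpha\in\Gamma}K(x+\alpha)=n^{d-1}K(nx).
\]

Let $\mathbf e$ be the first basis vector, and place the particles at $\alpha\pm\frac{q(t)}{2n}\mathbf e$ for $\alpha\in\Gamma$. Since $K$ is odd, a particle feels no force from its own sublattice. The other sublattice exerts the force $\pm\frac1{2n}K(q\mathbf e)$, which is parallel to $\mathbf e$ by reflection symmetry. Thus \eqref{newton} reduces to
\[
\ddot q=K(q\mathbf e)\cdot\mathbf e,
\]
an equation that does not involve $n$.

As $q\downarrow0$, the right-hand side is equivalent to $-cq^{1-d}$ for some $c>0$. Choose $q_0\in(0,1/2)$ such that it is negative on $(0,q_0]$, and take $q(0)=q_0$, $\dot q(0)=0$. Then $q$ is concave and decreasing, and it reaches $0$ at a finite time $t_*$. By conservation of energy,
\[
\tfrac12\dot q^2=\g(q\mathbf e)-\g(q_0\mathbf e)\longrightarrow\infty\qquad\text{as }t\uparrow t_*.
\]
Finally, the initial configuration is $q_0/n$-separated, and it has two particles in each cube of side $1/n$ centered on $\Gamma$. It is therefore $\Lambda$-regular, with $\Lambda$ depending only on $q_0$ and $d$.
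\end{proof}

\begin{thebibliography}{99}
\bibitem{BDJ} D. Bresch, M. Duerinckx, P.-E. Jabin, A duality method for mean-field limits with singular interactions, arXiv:2402.04695.
\bibitem{BJW} D. Bresch, P.-E. Jabin, Z. Wang, Mean field limit and quantitative estimates with singular attractive kernels, Duke Math. J. 172 (2023).
\bibitem{DJ} M. Duerinckx, P.-E. Jabin, A duality method for mean-field limits with singular interactions: the 2D Vlasov--Poisson equation and fluctuations, arXiv:2608.04104.
\bibitem{FP3} M. Feistl-Held, P. Pickl, On the mean-field limit for the Vlasov--Poisson system, arXiv:2504.01471.
\bibitem{FP2} M. Feistl-Held, P. Pickl, On the mean-field limit for the Vlasov--Poisson system in two dimensions, arXiv:2509.17821.
\bibitem{GHL} J. Goodman, T. Y. Hou, J. Lowengrub, Convergence of the point vortex method for the 2-D Euler equations, Comm. Pure Appl. Math. 43 (1990).
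\bibitem{H} M. Hauray, Wasserstein distances for vortices approximation of Euler-type equations, Math. Models Methods Appl. Sci. 19 (2009).
\bibitem{HJ} M. Hauray, P.-E. Jabin, Particle approximation of Vlasov equations with singular forces: propagation of chaos, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).
\bibitem{LP} D. Lazarovici, P. Pickl, A mean field limit for the Vlasov--Poisson system, Arch. Ration. Mech. Anal. 225 (2017).
\bibitem{L} G. Loeper, Uniqueness of the solution to the Vlasov--Poisson system with bounded density, J. Math. Pures Appl. 86 (2006).
\bibitem{MB} B. Marcos, T. Baertschiger, M. Joyce, A. Gabrielli, F. Sylos Labini, Linear perturbative theory of the discrete cosmological $N$-body problem, Phys. Rev. D 73 (2006).
\bibitem{Mo} J. Moser, On the volume elements on a manifold, Trans. Amer. Math. Soc. 120 (1965).
\bibitem{NN} P. T. Nam, T. T. Nguyen, Propagation of chaos with singular potentials: a weighted duality approach, arXiv:2611.25687.
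\bibitem{NS} Q. H. Nguyen, S. Serfaty, Singular mean-field limits via a multiscale mollification metric, arXiv:2607.10686.
\bibitem{S} S. Serfaty, Mean field limit for Coulomb-type flows, with an appendix by M. Duerinckx and S. Serfaty, Duke Math. J. 169 (2020).
\end{thebibliography}

\end{document}
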